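\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\BB}{\mathbb B}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}

\title{Dimension bounds for reflective\\ automorphic forms on complex balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that complex hyperbolic lattices with an automorphic form
vanishing only on mirrors of reflections exist only in bounded
dimension. The lattice need not be arithmetic or cocompact, and the
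weight and multiplicities are arbitrary. Hence, in large dimension, no
ball quotient is a weighted projective space and no algebra of
automorphic forms on the ball is free. For compact quotients and
mirrors that cross orthogonally, the dimension is at most five. Both
proofs adapt Kolpakov's farthest-facet projection to arrangements of
complex hyperplanes.
\end{abstract}

\section{Introduction}

Real hyperbolic reflection groups of finite covolume exist only in
bounded dimension,by theorems of Vinberg~\cite{Vinberg}, Prokhorov~\cite{Prokhorov} and
Khovanskii; Guo and Zheng~\cite{GZ} recently obtained the bound $81$.
Complex mirrors bound no chamber, and no such theorem is known for
complex reflection lattices, which occur at least up to dimension
thirteen~\cite{Allcock}. A natural substitute for the chamber is an
automorphic form whose zeros lie on the mirrors. Such a form exists,
for instance, whenever the algebra of automorphic forms is free.
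Maeda and Ohara~\cite{MO} exclude free algebras above dimension $154$
for arithmetic groups over imaginary quadratic fields of odd
discriminant, confirming part of a conjecture of Wang and
Williams~\cite{WW}. To our knowledge, no dimension bound was available
for general lattices or for forms with unrestricted multiplicities.
We prove one.

Let $\BB^n$, $n\ge2$, be the ball of negative lines in $\CC^{n,1}$,
with complex geodesics of curvature $-1$, and let
$\Gamma\subset\PU(n,1)$ be a lattice. A \emph{reflection} is a
nontrivial element of $\Gamma$ fixing a complex hyperplane pointwise.
This hyperplane $r^\perp$ is its \emph{mirror}, and the unit vector $r$
is a \emph{root}. An \emph{automorphic form} of weight $k\ge1$ is a
holomorphic function $f\not\equiv0$ on the cone of negative vectors,
homogeneous of degree $-k$, such that $|f|$ is invariant under the
preimage of $\Gamma$ in $\mathrm U(n,1)$. It is \emph{reflective} if all
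its zeros lie on mirrors.

\begin{theorem}[All lattices]\label{thm:general}
There is an absolute constant $N$ such that no lattice in $\PU(n,1)$
with $n>N$ has a reflective automorphic form.
\end{theorem}

\begin{theorem}[Orthogonal arrangements]\label{thm:orth}
Let $\Gamma$ be cocompact. Let $\mathcal A$ be a locally finite
$\Gamma$-invariant family of complex hyperplanes, any two of which are
disjoint or orthogonal. If the image of $\mathcal A$ in $\BB^n/\Gamma$
is the support of an ample effective divisor, then $n\le5$.
\end{theorem}

The divisor of an automorphic form on a compact quotient is ample, so
Theorem~\ref{thm:orth} applies to reflective forms whose zero mirrors
cross orthogonally. Let $\overline X$ denote the compactification of
$X=\BB^n/\Gamma$ by one point at each cusp~\cite{BB,Mok}.

\begin{corollary}\label{cor:free}
Let $n>N$. Then $\overline X$ is not a weighted projective space. In
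particular, the graded algebra of automorphic forms with trivial
character is not free. If $\Gamma$ is cocompact, then $-K_X$ is not nef.
\end{corollary}

The constant $N$ is given in terms of Margulis constants in dimensions
at most $242$. It is far larger than the bound of~\cite{MO} in the case
treated there. We do not bound the dimension of arbitrary lattices
generated by reflections, and we do not know whether five is attained
in Theorem~\ref{thm:orth}.

\subsection{Outline of the proofs}
Kolpakov~\cite[Section~2]{Kolpakov} bounds the dimension of real
right-angled polytopes by repeatedly projecting a point to the facet of
largest height. After $j$ steps all squared heights are below $1/j$,
which is too small for a face of low dimension. Both of our arguments
rest on this idea.

For Theorem~\ref{thm:general}, vanishing orders replace squared
heights. Dividing a form by its zeros along a subspace raises its
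weight by the vanishing order. We restrict to a complex geodesic along
which that order $M$ is largest. The resulting form of one variable has
weight greater than $M$, but each of its zeros and cusps has order
$O(M/n)$. A dimension-free consequence of the Margulis lemma bounds the
number of zeros per unit area. The valence formula then bounds $n$.

For Theorem~\ref{thm:orth}, the Lefschetz theorem gives a finite cycle
of top degree in the nerve of $\mathcal A$, which plays the part of
the polytope. After $n-2$ projections it becomes a polygon of complex
lines in $\BB^2$, and four consecutive sides violate the height bound.

The restriction is constructed in Section~\ref{sec:restrict}. Cusps
and interior zeros are estimated in Sections~\ref{sec:cusp}
and~\ref{sec:separate}. Section~\ref{sec:orth} treats orthogonal
arrangements and is independent of these three.

\subsection{Previous work}
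The corresponding problem for $\mathrm O(n,2)$ goes back to Gritsenko
and Nikulin~\cite{GN}; see~\cite{Ma,Wang} for reflective forms
and~\cite{VS} for free algebras. Restriction after division by the
zeros is the quasi-pullback of~\cite{BKPS}. The relation between a form
and its mirrors at a cusp, in Lemma~\ref{lem:expansion}, is close to
conditions studied by Looijenga~\cite{Looijenga}. The topology of
orthogonal arrangements is studied in~\cite{ACT}. Four classical
results enter the proofs.

\begin{proposition}[Shephard--Todd {\cite{ST}}]\label{prop:ST}
An irreducible finite unitary reflection group is either exceptional,
with rank at most $8$ and at most $126$ mirrors, or a monomial group
$G(m,p,l)$. The latter acts on $\CC^l$, or on the sum-zero hyperplane
if $m=1$.
\end{proposition}

Up to unit scalars, the roots of $G(m,p,l)$ are the vectors
$(e_i-\zeta e_j)/\sqrt2$ with $i\ne j$ and $\zeta^m=1$, and possibly the
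$e_i$. Roots of the first kind belong to reflections of order two. For
$l\ge3$ the group is transitive on the root lines of each kind.

\begin{proposition}[Margulis lemma, see {\cite{BGS}}]\label{prop:margulis}
For each $d$ there is $\varepsilon_d>0$ with the following property. A
discrete group of isometries of $\BB^d$, generated by elements moving
one point by less than $\varepsilon_d$, fixes a point of the closed
ball or preserves a pair of boundary points.
\end{proposition}

\begin{proposition}[Valence formula]\label{prop:valence}
Let $\Delta$ be a Fuchsian group of coarea $2\pi\kappa<\infty$. Let
$g\not\equiv0$ be holomorphic on the upper half-plane, with
$|g|(\im w)^{k/2}$ invariant under $\Delta$. Suppose that at each cusp
$c$, placed at infinity with width $t_c$, the function $e^{-i\nu_cw}g$
has a nonzero limit. Then
\[
 \sum_v\frac{\ord_vg}{e_v}+\sum_c\frac{\nu_ct_c}{2\pi}=\frac{k\kappa}2,
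\]
where $v$ runs over the quotient and $e_v$ is the order of the
stabilizer.
\end{proposition}

If the quotient has $s$ cone points and cusps altogether, then
Gauss--Bonnet gives $\kappa\ge s/2-2$. Since $\kappa\ge1/42$,
\begin{equation}\label{eq:170}
 s\le170\kappa .
\end{equation}

\begin{proposition}[Lefschetz, {\cite[Theorem~7.4]{Milnor}}]\label{prop:lef}
If $D$ is the support of an ample effective divisor on a smooth
projective variety $X$ of dimension $n$, then $\pi_i(X,D)=0$ for $i<n$.
\end{proposition}

We also use the standard structure of lattices. There are finitely
many conjugacy classes of finite subgroups and finitely many orbits of
cusps, and every parabolic fixed point is a cusp. The cusps have
disjoint precisely invariant horoballs whose complement has compact
quotient. Such a horoball meets only mirrors passing through its
center.

\section{Restriction to a geodesic of maximal order}\label{sec:restrict}

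Fix a reflective form $f$ of weight $k$. Let $a_H\ge0$ be its vanishing
order along the mirror $H=r_H^\perp$. For a point or complex totally
geodesic subspace $Y$, put
\[
 a(Y)=\sum_{H\supset Y}a_H .
\]
These integers are $\Gamma$-invariant and bounded. Let $M$ be the
maximum of $a(L)$ over all complex geodesics $L$.

A \emph{flat} is a nonempty intersection of mirrors, or $\BB^n$ itself.
Let $Y$ be a flat of positive dimension, with stabilizer $\Gamma_Y$.
The flats are locally finite, so $Y/\Gamma_Y\to X$ is proper. If $Y$
meets one of the horoballs above, it passes through its center. Thus
$Y/\Gamma_Y$ consists of a compact set and finitely many cusps with
compact cross-sections, centered at cusps of $\Gamma$. In particular,
it has finite volume. On the cone over $Y$, the function
\begin{equation}\label{eq:quasi}
 f_Y(x)=\frac{f(x)}{\prod_{H\supset Y}\ip{x}{r_H}^{a_H}}
\end{equation}
is holomorphic and homogeneous of degree $-k-a(Y)$, and its modulus is
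invariant under $\Gamma_Y$. Its vanishing order at $v\in Y$ is
$a(v)-a(Y)$.

To study a cusp, place it at infinity in the model
\[
 \BB^n=\{(w,z,1):z\in\CC^{n-1},\ \im w>|z|^2\}.
\]
Its stabilizer $\Gamma_\infty$ acts on the $z$-space as a
crystallographic group. The kernel is generated by a vertical
translation $w\mapsto w+t$ with $t>0$. Elements with trivial linear
part have the form
\begin{equation}\label{eq:heis}
 (w,z)\mapsto(w+2i\ip zb+i|b|^2+s,\ z+b),\qquad s\in\mathbb R.
\end{equation}
The commutator of two of them is the vertical translation by
$\pm4\im\ip b{b'}$. We identify mirrors through the cusp with affine
hyperplanes of the $z$-space. Their normal lines $\rho$ are finite in
number. Let $\sigma_\rho$ be the number of mirrors normal to $\rho$ per
unit area of $\rho$, counted with the multiplicities $a_H$.

\begin{lemma}[Expansion at a cusp]\label{lem:expansion}
As $\im w\to\infty$, locally uniformly in $z$,
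\begin{equation}\label{eq:nu}
 f(w,z,1)=e^{i\nu w}\bigl(\theta(z)+o(1)\bigr),
 \qquad\nu=\frac{\pi}{2(n-1)}\sum_\rho\sigma_\rho .
\end{equation}
Here $\theta$ is entire, its divisor is the sum of $a_HH$ over the
mirrors through the cusp, and $|\theta|e^{-\nu|z|^2}$ is periodic.
If $L$ is a one-dimensional flat through the cusp, then
$e^{-i\nu w}f_L$ has a nonzero limit there.
\end{lemma}
\begin{proof}
Each element of $\Gamma_\infty$ multiplies $f$ by a constant of modulus
one. Hence $f=\sum_\mu\theta_\mu(z)e^{i\mu w}$, where $\mu$ runs over a
real coset of $(2\pi/t)\mathbb Z$ and each $\theta_\mu$ is entire.
By~\eqref{eq:heis}, the function $|\theta_\mu|e^{-\mu|z|^2}$ is
periodic under a lattice of translations. For $\mu<0$ this makes
$\theta_\mu$ tend to zero at infinity, so $\theta_\mu=0$. Let $\nu$ be
the least exponent that occurs, and put $\theta=\theta_\nu$.

The function $e^{-i\nu w}f$ is holomorphic in $z$ and $u=e^{2\pi iw/t}$
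near $u=0$. Divide it locally by the equations of the mirrors through
the cusp, with their multiplicities. The quotient has no zeros for
small $u\ne0$ and does not vanish identically on $u=0$. Since zero
sets have pure codimension one, it has no zeros on $u=0$ either. This
gives the divisor of $\theta$ and the assertion about $f_L$.

Finally, the Euclidean Laplacian of the periodic function
$\log|\theta|-\nu|z|^2$ has mean zero. By the Poincar\'e--Lelong
formula, this says $2\pi\sum_\rho\sigma_\rho=4(n-1)\nu$.
\end{proof}

\begin{lemma}[Geodesic of maximal order]\label{lem:max}
Let $n>8$. There is a one-dimensional flat $L$ with $a(L)=M$. At every
point $v\in L$,
\begin{equation}\label{eq:order}
 \ord_vf_L=a(v)-M\le\frac{8M}{n-8}.
\end{equation}
\end{lemma}
\begin{proof}
Among the flats $Y$ of positive dimension with $a(Y)=M$, choose one of
least dimension. Suppose that $\dim Y\ge2$. Then every mirror meeting
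$Y$ contains it, so $f_Y$ has no zeros. Apply Lemma~\ref{lem:expansion}
to $f_Y$ and the lattice induced on $Y$. At each cusp $\nu=0$, and
$\theta$ is bounded, hence a nonzero constant. The invariant function
\[
 \log|f_Y(x)|+\tfrac12(k+M)\log|\ip xx|
\]
therefore tends to $+\infty$ in the cusps and attains a minimum on $Y$.
This is impossible, since it is strictly superharmonic on complex
geodesics. Thus $L=Y$ has dimension one.

Let $W_v$ be the finite group generated by the reflections fixing $v$,
acting on the tangent space at $v$. We find a complex geodesic $L'$
through $v$ with
\begin{equation}\label{eq:loss}
 a(v)-a(L')\le8a(v)/n .
\end{equation}
If $W_v$ has rank less than $n$, take $L'$ in its fixed set.
Otherwise let its irreducible components have ranks $n_j$, and let
$D_j$ be the sum of $a_H$ over the mirrors of the $j$th component. Then
$\sum n_j=n$ and $\sum D_j=a(v)$, so $D_j/n_j\le a(v)/n$ for some $j$.

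A tangent line in the $j$th summand lies on all mirrors of the other
components. If $n_j\le8$, any such line loses at most
$D_j\le8D_j/n_j$. If $n_j>8$, the component is monomial on $l\ge n_j$
coordinates. The line spanned by $e_i$, or by its projection when
$m=1$, lies on every mirror whose root does not involve $e_i$. Each
root involves at most two coordinates, so for some $i$ the loss is at
most $2D_j/l$. This proves~\eqref{eq:loss}. Since $a(L')\le M$, we
obtain $a(v)\le nM/(n-8)$.
\end{proof}

\section{A bound at the cusps}\label{sec:cusp}

The maximality of $M$ also controls the order of $f_L$ at a cusp.

\begin{lemma}\label{lem:cusp}
At every cusp of $\Gamma$,
\[
 \frac{\nu t}{2\pi}\le\frac{756M}{n-1}.
\]
\end{lemma}
\begin{proof}
Let $a_\rho$ be the largest multiplicity of a mirror through the cusp
normal to $\rho$. The reflections in the mirrors normal to $\rho$ generate a discrete
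group of orientation-preserving isometries of the Euclidean plane
$\rho$. Its rotation centers are not collinear, because the mirrors are
permuted by a lattice of translations of $\CC^{n-1}$. It is therefore
a plane crystallographic group.

Let $A$ be the area of a cell of its translation lattice. The
commutator of two basic translations gives $t\le4A$. A cell contains
at most six rotation centers, so $\sigma_\rho\le6a_\rho/A$. Hence
$t\sigma_\rho\le24a_\rho$, and~\eqref{eq:nu} gives
\[
 \frac{\nu t}{2\pi}\le\frac6{n-1}\sum_\rho a_\rho .
\]
It remains to prove that $\sum_\rho a_\rho\le126M$.

The linear parts of the reflections in $\Gamma_\infty$ generate a
finite reflection group $G$. Put $a_\rho=0$ for any root line of $G$
not normal to a mirror through the cusp. Then $a_\rho$ is
$G$-invariant. For each irreducible component of $G$, let $S_j$ be the
sum of $a_\rho$ over its root lines. We find a point $z_j$ in the
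corresponding summand of $\CC^{n-1}$ at which the mirrors of this
component have total multiplicity at least $S_j/126$.

If the component is $G(m,p,l)$ with $l\ge2$, it contains
$\operatorname{diag}(\zeta,\zeta^{-1},1,\ldots,1)$ with $\zeta$ of
order $m$. This element preserves a lattice in $\CC^{n-1}$ and has at
most four real-linear eigenvalues different from one. Thus
$\varphi(m)\le4$ and $m\le12$. Consequently, a component that is
exceptional or has rank at most two has at most $126$ root lines. In
that case a point on one mirror of largest multiplicity suffices.

Otherwise $l\ge3$. Let $a$ and $a'$ be the values of $a_\rho$ on the
root lines of the first and second kinds, with $a'=0$ if there are none
of the second kind. Then
\[
 S_j=m\binom l2a+la'\le13\max\Bigl\{\binom l2a,\ la'\Bigr\}.
\]
If $a'>0$, mirrors of multiplicity $a'$ normal to $e_1,\ldots,e_l$ meet
in a point of multiplicity at least $la'$. If $a>0$, choose mirrors of
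multiplicity $a$ normal to the $l-1$ vectors $e_i-e_{i+1}$. They have a
common point, and their reflections generate a symmetric group fixing
it. All $\binom l2$ reflections of this group are conjugate, so the
point has multiplicity at least $\binom l2a$. This supplies $z_j$.

The complex geodesic $L'=\{z=\sum_jz_j\}$ satisfies
$M\ge a(L')\ge\sum_jS_j/126$, as required.
\end{proof}

\section{The general bound from separation of zeros}\label{sec:separate}

Let $L$ be a one-dimensional flat. A \emph{crossing point} is a point
of $L$ on a mirror not containing $L$. We show that the density of
crossing points is bounded independently of $n$. The Margulis constant
depends on the dimension, so we first isolate the feature of finite
reflection groups that allows us to work with boundedly many roots.

\begin{lemma}\label{lem:path}
Let $\alpha_1,\ldots,\alpha_h$, $h\ge9$, be roots of a finite reflection
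group, with $\ip{\alpha_i}{\alpha_{i+1}}=-1/2$ and all other pairs
orthogonal. They lie in a monomial component, and
\[
 \alpha_i=(\epsilon_i-\epsilon_{i+1})/\sqrt2,
\]
where $\epsilon_1,\ldots,\epsilon_{h+1}$ are unit multiples of distinct
coordinate vectors. Every root of the group is orthogonal to all but at
most two of the $\epsilon_i$.
\end{lemma}
\begin{proof}
The roots are linearly independent and lie in one component, which is
monomial by Proposition~\ref{prop:ST}. A root $e_i$ has no product of
modulus $1/2$ with another root. So each $\alpha_i$ is supported on
exactly two coordinates.

Consider all the $\alpha_i$ with one given support. They do not exhaust
the path, since they span at most a plane. Any other $\alpha_j$ is
orthogonal to all of them or to none. In a path with at least four
vertices, a proper set of vertices with this property is a single
vertex. Thus the supports are distinct. Consecutive supports share one
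coordinate and all other pairs are disjoint, so the supports form a
path of coordinates. The products $-1/2$ then match the phases as
stated. The last assertion holds because a root involves at most two
coordinates.
\end{proof}

Put $\delta=\frac12\min_{d\le242}\varepsilon_d$.

\begin{lemma}[Separation]\label{lem:separation}
If $v\ne v'$ are crossing points of $L$ at distance less than $\delta$,
then some element of $\Gamma_L$ acts on $L$ as a nontrivial rotation
about $v$.
\end{lemma}
\begin{proof}
Let $r,r'$ be roots of mirrors crossing $L$ at $v,v'$. The reflections
fixing $L$ pointwise generate a finite group $W_L\subset W_v\cap W_{v'}$.
Its roots span a positive definite space $U$ of dimension $n-1$.
Since $v\ne v'$, the space $U$ together with $r,r'$ spans $\CC^{n,1}$.
If $r\perp U$, the reflection in $r$ is the required element. We assume
that $r\not\perp U$ and derive a contradiction.

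\smallskip\noindent\emph{Choice of roots.}
The root $r$ is nonorthogonal to at most eight irreducible components
of $W_L$. Indeed, choose in each such component a root not orthogonal
to $r$. These roots are mutually orthogonal and lie in one component of
$W_v$. If that component is exceptional, there are at most eight. If it
is monomial, each shares a coordinate with $r$, and no three mutually
orthogonal roots share a coordinate; so there are at most four. The
same applies to $r'$.

Discard the components of $W_L$ orthogonal to both $r$ and $r'$. At
most sixteen remain, and together with $r,r'$ they still span an
indefinite space. In each remaining component choose a basis of roots,
arbitrarily if the rank is at most fifteen. A component of larger rank
is some $G(m,p,l)$ with $l\ge16$. Apply Lemma~\ref{lem:path} to its
roots
\[
 \alpha_i=(e_i-e_{i+1})/\sqrt2,\qquad1\le i<l,
\]
first in $W_v$ and then in $W_{v'}$. After renumbering the
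coordinates, both $r$ and $r'$ are orthogonal to $e_i-e_j$ for all
$i,j\ge5$. In the new numbering take the basis
$\alpha_1,\ldots,\alpha_{l-1}$, adding one root
$(e_1-\zeta e_2)/\sqrt2$ with $\zeta\ne1$ if $m>1$.

Let $\Sigma$ consist of these bases and $r,r'$. Its Gram matrix is
indefinite. Let $\Sigma_0$ be obtained by deleting the $\alpha_i$ with
$i\ge15$ from each large component. Then
$|\Sigma_0|\le16\cdot15+2=242$, and all deleted roots are orthogonal
to $r$.

Let $G_0$ be generated by one reflection for each root of $\Sigma_0$.
The generators move $v$ by less than $2\delta$. They preserve the ball
determined by the span of $v$ and $\Sigma_0$, which has dimension at
most $242$. Proposition~\ref{prop:margulis} leaves two cases.

\smallskip\noindent\emph{The group $G_0$ fixes a point of the closed ball.}
A reflection fixes only those points of the closed ball that lie in the
closure of its mirror. So all roots of $\Sigma_0$ are orthogonal to the
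fixed point. If there is an interior fixed point, $G_0$ is finite.
Otherwise $G_0$ is infinite and preserves the horospheres at its fixed
point. That point is then a cusp of $\Gamma$, and the linear parts of
$G_0$ form a finite group. Either way, the Gram matrix of $\Sigma_0$ is
realized by roots of a finite reflection group in a positive definite
space.

For each large component, apply Lemma~\ref{lem:path} to
$\alpha_1,\ldots,\alpha_{14}$ in this realization. We obtain vectors
$\epsilon_1,\ldots,\epsilon_{15}$. Every other root of $\Sigma_0$ is
orthogonal to $\alpha_5,\ldots,\alpha_{14}$, so it has equal products
with $\epsilon_5,\ldots,\epsilon_{15}$. At most two of these products
are nonzero, hence all vanish. Thus $\alpha_{14}$ is the only root of
$\Sigma_0$ not orthogonal to $\epsilon_{15}$. In particular, the
vectors $\epsilon_{15}$ of different large components are orthogonal.

For each large component, adjoin new orthonormal vectors
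$\epsilon_{16},\ldots,\epsilon_l$ and represent $\alpha_i$, $i\ge15$, by
$(\epsilon_i-\epsilon_{i+1})/\sqrt2$. This realizes the whole Gram
matrix of $\Sigma$ in a positive definite space, a contradiction.

\smallskip\noindent\emph{The group $G_0$ has no fixed point and preserves
a pair of boundary points.}
Let $\Pi$ be the plane of signature $(1,1)$ spanned by this pair. A
generator exchanging the two points has its root in $\Pi$. A generator
fixing both has its root in $\Pi^\perp$. If the exchanging generators
had at most one mirror, $G_0$ would fix a point of the geodesic joining
the pair. So there are at least two such mirrors. Any two of them are
disjoint, since their roots span $\Pi$.

A mirror containing $L$ meets the mirror of every root of $\Sigma_0$.
Therefore $r,r'\in\Pi$, and all other roots of $\Sigma_0$ lie in
$\Pi^\perp$. It follows that $r$ is orthogonal to all the chosen bases,
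and hence to $U$. This contradicts our assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $f$ be reflective, with $n>8$, and take $L$ from
Lemma~\ref{lem:max}. Write $2\pi\kappa$ for the area of $L/\Gamma_L$.
By Lemma~\ref{lem:separation}, the crossing points that are not cone
points are centers of disjoint embedded discs of radius $\delta/2$ in
this quotient. Each disc has area at least $\pi\delta^2/4$, so there
are at most $8\kappa/\delta^2$ such points. By~\eqref{eq:170}, there are
at most $170\kappa$ cone points and at most $170\kappa$ cusps.

The form $f_L$ has weight $k+M$ and vanishes only at crossing points.
A vertical translation preserves every complex geodesic through its
cusp, so each cusp of $L/\Gamma_L$ has width $t_c\le t$.
Proposition~\ref{prop:valence}, together with
Lemmas~\ref{lem:expansion}, \ref{lem:max} and~\ref{lem:cusp}, gives
\begin{equation}\label{eq:final}
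 \frac{(k+M)\kappa}2\le
 \frac{8M}{n-8}\Bigl(170+\frac8{\delta^2}\Bigr)\kappa
 +\frac{756M}{n-1}\,170\kappa .
\end{equation}
Since $k>0$, this forces $M>0$ and
$n-8<2(764\cdot170+64/\delta^2)$. We may take
\[
 N=260000+128/\delta^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:free}]
The variety $\overline X$ is normal and projective. The automorphic
bundle $\LL$ extends to an ample $\QQ$-line bundle on it, and sections
of its powers are automorphic forms~\cite{BB,Mok}. Let $m_H$ be the
order of the pointwise stabilizer of a mirror $H$, and let $D_H$ be the
closure of its image. The ramification formula reads
\[
 K_{\overline X}+B\sim_{\QQ}(n+1)\LL,
 \qquad B=\sum\Bigl(1-\frac1{m_H}\Bigr)D_H ,
\]
with the sum taken over orbits of mirrors.

Suppose that $\overline X$ is a weighted projective space. Its class
group has rank one and $-K_{\overline X}$ is ample, so
$B\sim_{\QQ}c\LL$ with $c>0$. A multiple of $B$ is then the divisor of a
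reflective form, contrary to Theorem~\ref{thm:general}. The variety
$\overline X$ is the Proj of the algebra of automorphic forms, so that
algebra is not free.

Now let $\Gamma$ be cocompact and $-K_X$ nef. Then $B$ is ample. Put
$a_H=m_H-1$, and replace $f$ by the canonical section of the
equivariant line bundle $\mathcal M=\mathcal O(\sum a_HH)$, which is the
pullback of $B$. Formula~\eqref{eq:quasi} now defines a section of
$\mathcal M\otimes\LL^{a(Y)}$ on $Y$, twisted by a unitary character.
This bundle has positive degree on every curve in $Y/\Gamma_Y$.
Hence the section has a zero, which gives the first assertion of
Lemma~\ref{lem:max}. On $L/\Gamma_L$ its weighted number of zeros exceeds
$M\deg\LL=M\kappa/2$. The remaining estimates use only the invariance
of the numbers $a_H$, so again $n\le N$.
\end{proof}

\section{The orthogonal bound from repeated projection}\label{sec:orth}

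In this section a root means a unit normal to a hyperplane of
$\mathcal A$; no reflections are needed. If $\ip qq=-1$, the
\emph{height} of a root $r$ at $q$ is $|\ip qr|$. Roots of disjoint
hyperplanes satisfy $|\ip r{r'}|\ge1$. The following lemma takes the
place of the spherical code bound in~\cite{Kolpakov}.

\begin{lemma}\label{lem:four}
Let $r_1,\ldots,r_4\in\CC^{2,1}$ be unit vectors. Suppose that
consecutive ones are orthogonal and that the other three pairs have
products of modulus at least one. Then at every point some $r_i$ has
height greater than $1/2$.
\end{lemma}
\begin{proof}
The nonorthogonal pairs form the path $r_3,r_1,r_4,r_2$. After changing
phases, their products are
\[
 \ip{r_3}{r_1}=-a,\qquad\ip{r_1}{r_4}=-b,\qquad\ip{r_4}{r_2}=-c,
 \qquad a,b,c\ge1.
\]
The Gram determinant vanishes, so
$a^2c^2=a^2+c^2+b^2-1\ge2ac$. Hence $ac\ge2$ and $a+c\ge2\sqrt2$. For
$x=2r_1+r_2+r_3+2r_4$ we get
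\[
 \ip xx=10-4(a+c)-8b\le2-8\sqrt2<-9 .
\]
Since $q^\perp$ is positive definite, $\ip xx\ge-|\ip xq|^2$. Thus
$|\ip xq|>3$, which is impossible if all four heights are at most $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orth}]
Suppose that $n\ge6$. Passing to a subgroup of finite index, assume
that $\Gamma$ is torsion-free. Let $Z\subset\BB^n$ be the union of the
hyperplanes and $D\subset X$ its image. By Proposition~\ref{prop:lef},
$Z$ is $(n-2)$-connected and is the universal cover of $D$.

Nonempty intersections of hyperplanes are convex, so $Z$ is homotopy
equivalent to the nerve of $\mathcal A$. The simplices of the nerve are
the sets of hyperplanes with mutually orthogonal roots. Its dimension
is therefore at most $n-1$. If its homology in degree $n-1$ vanished,
$Z$ would be contractible, and $D\to X$ would be a homotopy
equivalence. But $H_{2n}(X)\ne0=H_{2n}(D)$. So the nerve carries a
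nonzero finite simplicial cycle of degree $n-1$.

Choose any $q$ with $\ip qq=-1$. Among the roots in the support of the
cycle, let $r$ have the largest height $h$, and put
\[
 q'=\frac{q-\ip qr\,r}{\sqrt{1+h^2}} .
\]
Then $q'\perp r$ and $\ip{q'}{q'}=-1$. The link of $r$ in the cycle is a
nonzero cycle of degree $n-2$, supported on roots orthogonal to $r$.
Their heights at $q'$ are their heights at $q$ divided by
$\sqrt{1+h^2}$, and so are at most $h/\sqrt{1+h^2}$. Repeat this step
inside $r^\perp$. As in~\cite[Section~2]{Kolpakov}, all squared heights
after $j$ steps are less than $1/j$.

After $n-2$ steps we have a nonzero $1$-cycle supported on roots in a
copy of $\CC^{2,1}$, all of squared height less than $1/(n-2)\le1/4$.
The orthogonality graph of these roots contains a circuit. A shortest
circuit has no chords. It is not a triangle, because $\CC^{2,1}$ has no
three orthonormal positive vectors. It is not a quadrilateral, because
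two independent vectors have a one-dimensional orthogonal complement.
Its length is therefore at least five, and four consecutive vertices
contradict Lemma~\ref{lem:four}.
\end{proof}

\end{document}
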